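\documentclass[11pt]{article}
\usepackage[fleqn]{amsmath}
\usepackage{amsthm,amssymb}

\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Comod}{Comod}
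\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Vect}{Vec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Intertwining operators, Frobenius twists, and the Noetherian
property of twisted function algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We first recall a related construction of Karolinsky, Muzykin, Stolin and
Tarasov \cite{KMST}. Let $G$ be an algebraic group,
$\OO(G)$ its algebra of regular functions, and $M$ a module over
$\g=\Lie G$. The space $\Hom_\g(M,M\otimes\OO(G))$ is an associative algebra
with the product
\begin{equation}\label{star}
\varphi*\varphi'=(\id\otimes m)\circ(\varphi\otimes\id)\circ\varphi',
\end{equation}
where $m$ multiplies functions. Suppose $G$ is simple and $M$ is a generic
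Verma module. It is shown in \cite{KMST} that this is an algebra of functions
whose product is deformed by the dynamical twist of \cite{EV}, and that it
is a quotient of $U\g$. So the ring structure of the deformed algebra, which
is hard to see from the twist, can be read off the module $M$.

Algebras of a similar form appear below for arbitrary twists
over $\Fp$. Let $G$ be an affine algebraic group and $J$ a Hopf
$2$-cocycle (a Drinfeld twist) for $G$. It deforms $\OO(G)$ to an algebra
$\OO(G)_J$ and to a cotriangular Hopf algebra $\OO(G)^J$ \cite{EG}. The
problem we settle is whether these algebras are always Noetherian. Gelaki
proved that they are for connected nilpotent groups over $\mathbb C$
\cite{G2,G3}, and he ended \cite{G2} with conjectures on the ring structure
of $\OO(G)_J$ for arbitrary $G$. His recent papers treat twists of connected
solvable groups \cite{G4} and of finite extensions of tori \cite{G5}. As far
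as we know, the general case has been open, already for $GL_N$.

We obtain results of two kinds. The first concerns positive characteristic.
There twists of finite group schemes were classified in \cite{G1}, where the
case of infinite group schemes is left open. We classify the twists of every
affine group scheme $G$ of finite type over $\Fp$ (Theorem
\ref{classification}). Each of them comes from a projective representation
$M$ of a \emph{finite} subgroup scheme $L\subset G$, and
\[
\OO(G)_J\simeq\Hom_L(M,M\otimes\OO(G))
\]
with the product \eqref{star}. The reason is a counting argument. The
Frobenius twists of a representation all have the same dimension, while a
finitely generated algebra over a finite field has only finitely many modules
of a given dimension.

The second holds over any field. For every $G$, every $J$ and every finitely
generated commutative $G$-algebra $A$, the twisted algebra $A_J$ is
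Noetherian (Theorem \ref{main}). This includes $\OO(G)_J$ and $\OO(G)^J$.
The proof applies to quantum matrices as well, for all values of $q$. It
shows that a Hecke symmetry whose exterior algebra has the classical Hilbert
series has Noetherian domains as its symmetric algebra and its FRT
bialgebra, provided $[N]_q!\neq0$ (Theorem \ref{hecke}). For these symmetric
algebras, introduced by Gurevich \cite{Gu}, this is what the conjectures on
regular algebras going back to \cite{AS} predict. It was known for special
families, such as the multiparameter quantum spaces \cite{AST} and the
set-theoretic solutions \cite{GV}, and in dimension three \cite{ATV}.

Three ideas are borrowed. The support of a twist comes
from \cite{EG,G1,G2}. Proving the Noetherian property by reduction to a
finite field goes back to Artin, Tate and Van den Bergh \cite{ATV}. The use
of Steinberg modules to extend a functor from tilting modules is taken from
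\cite{CEH}.

The paper is arranged as follows. Section \ref{modular} contains the
classification over $\Fp$. In Section \ref{tilting} we use tilting modules
to encode a twist of quantum matrices by finitely many matrices, so that it
can be specialized. In Section \ref{lifting} we pass from $\Fp$ to an
arbitrary field and prove the main theorems. Finally, Section \ref{supports}
applies the Noetherian property to supports of twists in characteristic $p$
and gives an example.

Throughout, group schemes are affine and of finite type, and Noetherian means
left and right Noetherian. The ground field $\kk$ is algebraically closed.
This is no restriction in Section \ref{lifting}, because being Noetherian and
being a domain descend along field extensions.

\section{Twists and intertwining operators}\label{modular}

\subsection{General construction}

Let $B$ be a bialgebra and $\Comod B$ the category of its finite dimensional
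right comodules. We use Sweedler notation without the summation sign.

\begin{definition}
A \emph{Hopf $2$-cocycle} on $B$ is a convolution invertible bilinear form
$J$ on $B$ such that $J(a,1)=J(1,a)=\varepsilon(a)$ and
\[
J(a_1b_1,c)J(a_2,b_2)=J(a,b_1c_1)J(b_2,c_2).
\]
\end{definition}

The maps $u\otimes w\mapsto u_0\otimes w_0\,J(u_1,w_1)$ form a monoidal
structure on the forgetful functor $\Comod B\to\Vect$. We denote the
resulting fiber functor (exact faithful monoidal functor) by $F_J$. A fiber
functor is called \emph{classical} if it preserves dimensions. As a linear
functor, an exact functor to $\Vect$ is determined up to isomorphism by the
dimensions of its values on simple comodules. Hence isomorphism classes of
classical fiber functors are the same as gauge classes of cocycles.

If $A$ is a comodule algebra, then $A_J=F_J(A)$ is the space $A$ with the
product $a\cdot b=a_0b_0J(a_1,b_1)$. We may also regard $B$ as a comodule
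algebra over $B^{\rm cop}\otimes B$ and twist it by $J^{-1}\otimes J$. This
gives the product
\[
a\cdot b=J^{-1}(a_1,b_1)\,a_2b_2\,J(a_3,b_3).
\]
With the old coproduct we get a bialgebra $B^J$, which is a Hopf algebra if
$B$ is. The monoidal categories $\Comod B$ and $\Comod B^J$ are equivalent,
and $F_J$ corresponds to the forgetful functor of $B^J$.

\begin{lemma}\label{elementary}
Let $A$ be a comodule algebra.

$(1)$ If $Z,E\subset A$ are subcomodules, then the subspace $ZE$ is the same
for the products of $A$ and $A_J$.

$(2)$ If $A$ is connected graded by subcomodules, then
$\Tor^{A_J}(\kk,\kk)\simeq\Tor^A(\kk,\kk)$ as bigraded spaces.
\end{lemma}

\begin{proof}
The two multiplication maps on $Z\otimes E$ differ by an automorphism of
$Z\otimes E$, which gives (1). The bar complex of $A$ is a complex of
comodules, and $F_J$ takes it to the bar complex of $A_J$. This gives (2).
\end{proof}

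Now we turn to finite group schemes. Let $L$ be one, and let
$\psi:L\times L\to\mathbb G_m$ be a $2$-cocycle. Assume that $\psi$ is
\emph{nondegenerate}, i.e., that the twisted group algebra $\kk^\psi[L]$ is
simple, and let $M$ be its simple module. For $U\in\Rep L$ set
\[
F_M(U)=\Hom_L(M,M\otimes U).
\]
The $\kk^\psi[L]$-module $M\otimes U$ is a multiple of $M$, so the evaluation
map $M\otimes F_M(U)\to M\otimes U$ is bijective. Therefore composition of
intertwiners, $\varphi\otimes\varphi'\mapsto(\varphi\otimes\id)\varphi'$, is
an isomorphism $F_M(U)\otimes F_M(U')\to F_M(U\otimes U')$. Thus $F_M$ is a
classical fiber functor. The following theorem is the rank one case of the
classification of exact module categories over a finite group scheme.

\begin{theorem}[Gelaki; see \cite{G1}]\label{finite}
If $H$ is a finite group scheme, then every fiber functor on $\Rep H$ is
isomorphic to $F_M\circ\Res^H_L$ for some closed subgroup scheme
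$L\subset H$ and some nondegenerate $\psi$.\qed
\end{theorem}

\begin{proposition}\label{center}
Let $A$ be a finitely generated commutative $L$-algebra. Then
$F_M(A)=\Hom_L(M,M\otimes A)$, with the product \eqref{star}, is a finite
module over its finitely generated central subalgebra $A^L$.
\end{proposition}

\begin{proof}
This algebra is the subalgebra $(\End M\otimes A)^L$ of $\End M\otimes A$.
Since $L$ is finite, $A^L$ is finitely generated and $A$ is a finite
$A^L$-module \cite[\S12]{Mu}. So $F_M(A)$ is a submodule of a finite module
over the Noetherian ring $A^L$.
\end{proof}

\subsection{The support of a twist}

Let $B$ be a commutative bialgebra and $J$ a cocycle on it. Write $F=F_J$
and $K=B^J$. The flip in $\Comod B$ gives natural isomorphisms
\[
\sigma_{U,W}:F(U)\otimes F(W)\to F(W)\otimes F(U),\qquad
\sigma_{W,U}=\sigma_{U,W}^{-1}.
\]
They have the form $u\otimes w\mapsto w_0\otimes u_0\,r(u_1,w_1)$ for a
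bilinear form $r$ on $K$. The hexagon identities say that
$u\cdot x=u_0\,r(u_1,x)$ is a right action of $K$ on $F(U)$, compatible with
tensor products. Denote this module by $\Phi(U)$. We get an exact monoidal
functor $\Phi$ from $\Comod B$ to the category $\Mod K$ of finite dimensional
right $K$-modules, and
\begin{equation}\label{sigma}
\sigma_{U,W}(u\otimes w)=w_0\otimes u\cdot w_1.
\end{equation}
Let $\CC\subset\Mod K$ be the full subcategory of subquotients of the modules
$\Phi(U)$. It is abelian and monoidal.

\begin{lemma}\label{symmetric}
The maps $\sigma$ induce a symmetry on $\CC$, and $\Phi$ is a symmetric
monoidal functor to $\CC$.
\end{lemma}

\begin{proof}
If $E\subset\Phi(U)$ is a submodule, then $\sigma_{U,W}$ maps
$E\otimes F(W)$ onto $F(W)\otimes E$, by \eqref{sigma}. Since
$\sigma_{U,W}=\sigma_{W,U}^{-1}$, the same holds in the second variable. So
$\sigma$ induces $K$-linear isomorphisms $E\otimes E'\to E'\otimes E$ for all
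subquotients $E,E'$. Formula \eqref{sigma} shows that they commute with
$K$-linear maps in the first variable, and by symmetry also in the second. In
particular they do not depend on how $E$ and $E'$ are presented as
subquotients. The axioms of a symmetry are inherited from $\Comod B$.
\end{proof}

The next statement is known (cf.\ \cite{G1,G2}). We include a proof that is
valid in every characteristic.

\begin{proposition}\label{support}
Let $B=\OO(G)$ for a group scheme $G$. There are a closed subgroup scheme
$H\subset G$ and a symmetric monoidal equivalence $\CC\simeq\Rep H$ that
identifies $\Phi$ with $\Res^G_H$.
\end{proposition}

\begin{proof}
The category $\CC$ is rigid, because the dual of a subquotient of $\Phi(U)$
is a subquotient of $\Phi(U^*)$. The object $\Omega=\Phi(\OO(G))$ is a
commutative algebra in $\Ind\CC$, and each $\Omega\otimes\Phi(U)$ is a free
$\Omega$-module of finite rank. Let $\Omega'$ be the quotient of $\Omega$ by
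a maximal proper ideal. It is a simple module over itself, so
$\kk'=\Hom(\mathbf 1,\Omega')$ is a field. For $E\in\CC$ the module
$\Omega'\otimes E$ is a subquotient of a finite free $\Omega'$-module, hence
is free. Thus $E\mapsto\Hom(\mathbf 1,\Omega'\otimes E)$ is a symmetric fiber
functor over $\kk'$.

So $\CC$ is Tannakian. It has a tensor generator and $\kk$ is algebraically
closed, hence $\CC\simeq\Rep H$ for some $H$ \cite[6.20]{De}. All symmetric
fiber functors on $\Rep G$ over $\kk$ are isomorphic. Therefore $\Phi$ is the
restriction along a homomorphism $H\to G$. This homomorphism is a closed
embedding, because every object of $\CC$ is a subquotient of some $\Phi(U)$
\cite[2.21]{DM}.
\end{proof}

We call $H$ the \emph{support} of $J$. The functor $F$ is the composition of
$\Res^G_H$ with a fiber functor on $\Rep H$, namely the forgetful functor of
$\CC$.

\subsection{The case of $\Fp$}

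Let $\kk$ have characteristic $p$. If a representation $U$ has matrix
coefficients $t_{ij}$, we write $U^{(s)}$ for the representation with matrix
coefficients $t_{ij}^{p^s}$.

\begin{lemma}\label{periodic}
Let $U$ be a representation of a group scheme $H$. If
$U^{(a)}\simeq U^{(b)}$ for some $a<b$, then the image of $H$ in $GL(U)$ is
finite.
\end{lemma}

\begin{proof}
Each $t_{ij}^{p^b}$ is a linear combination of the $t_{kl}^{p^a}$. So the
commutative algebra generated by the $t_{ij}$ is finite dimensional.
\end{proof}

\begin{proposition}\label{pigeonhole}
If $\kk=\Fp$, then the support of every Hopf $2$-cocycle on $\OO(G)$ is
finite.
\end{proposition}

\begin{proof}
Choose a representation $V$ whose matrix coefficients generate the algebra
$\OO(G)$. By Lemma \ref{elementary} they also generate $K$. Hence, by
\eqref{sigma}, the module $\Phi(U)$ is determined by the matrix of
$\sigma_{U,V}$. Fix a basis of $F(V)$ and a finite field $\kk_0$ containing
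the entries of $\sigma_{V,V}$. Call $U$ \emph{rational} if $F(U)$ has a basis
in which both $\sigma_{U,U}$ and $\sigma_{U,V}$ have entries in $\kk_0$. Thus
$V$ is rational.

We claim that $U^{(1)}$ is rational whenever $U$ is. Indeed, $U^{(1)}$ is the
image of the natural map from the $S_p$-invariants of $U^{\otimes p}$ to the
$S_p$-coinvariants. Since $F$ is exact and monoidal, $F(U^{(1)})$ is the
image of the same map for $F(U)^{\otimes p}$, on which $S_p$ acts through
$\sigma_{U,U}$. This subquotient is defined over $\kk_0$. Its braidings with
itself and with $F(V)$ are induced by products of copies of $\sigma_{U,U}$
and $\sigma_{U,V}$. So they are defined over $\kk_0$ too.

Thus all $V^{(s)}$ are rational. The spaces $F(V^{(s)})$ all have dimension
$\dim V$, and there are only finitely many matrices of a given size over
$\kk_0$. Hence $\Phi(V^{(a)})\simeq\Phi(V^{(b)})$ for some $a<b$. By
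Proposition \ref{support}, $V^{(a)}$ and $V^{(b)}$ are isomorphic as
$H$-modules. Since $V$ is faithful, $H$ is finite by Lemma \ref{periodic}.
\end{proof}

\begin{theorem}\label{classification}
Let $G$ be a group scheme over $\Fp$. The map
$(L,\psi)\mapsto F_M\circ\Res^G_L$ is a bijection from the set of conjugacy
classes of pairs formed by a finite subgroup scheme $L\subset G$ and a
nondegenerate class $\psi\in H^2(L,\mathbb G_m)$ onto the set of gauge
classes of Hopf $2$-cocycles on $\OO(G)$. If $J$ corresponds to $(L,\psi)$,
then for every commutative $G$-algebra $A$
\[
A_J\simeq\Hom_L(M,M\otimes A)
\]
with the product \eqref{star}.
\end{theorem}

\begin{proof}
Surjectivity follows from Propositions \ref{support} and \ref{pigeonhole} and
Theorem \ref{finite}. Isomorphic fiber functors take $A$ to isomorphic
algebras, which gives the last statement.

A fiber functor determines the algebra $(\End M\otimes\OO(G))^L$ together
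with the action of $G$ by translations on the other side. This is the algebra
of sections of a bundle of matrix algebras on the affine scheme $G/L$. Its
center $\OO(G/L)$ determines $L$ up to conjugacy. Its fiber at the base point
is the $L$-algebra $\End M$, which determines the class $\psi$. This proves
injectivity.
\end{proof}

We need a version for the monoid $M_N$ of $N\times N$ matrices. Let $V$ be
its standard representation.

\begin{corollary}\label{monoid}
Let $\kk=\Fp$, and let $J$ be a cocycle on $\OO(M_N)$. Then $\Sym(V)_J$ is a
finite module over a finitely generated central subalgebra.
\end{corollary}

\begin{proof}
By Theorem \ref{classification} and Proposition \ref{center}, it suffices to
extend $F_J$ to a classical fiber functor on $\Rep GL_N$.

The one-dimensional module $\Phi(\det)$ is a character of $K$. Its values on
the generators $t_{ij}$ form a matrix $g$, which is invertible by
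\eqref{sigma}. The module $\Phi(\det)^{\otimes n}$ corresponds to $g^n$.
Every element of $GL_N(\Fp)$ has finite order, so $\Phi(\det)$ is an
invertible object of $\CC$.

The symmetric monoidal category $\Rep GL_N$ is obtained from
$\Comod\OO(M_N)$ by inverting the object $\det$. By Lemma \ref{symmetric},
$\Phi$ therefore extends to a symmetric monoidal functor
$\Rep GL_N\to\CC$, which sends $U\otimes\det^{-n}$ to
$\Phi(U)\otimes\Phi(\det)^{-n}$. It is exact and preserves dimensions. Now
compose it with the forgetful functor.
\end{proof}

\section{Tilting modules and quantum matrices}\label{tilting}

A cocycle has infinitely many structure constants, and these need not lie in
a finitely generated ring. In this section we replace them by finitely many.

\subsection{General results}

\begin{definition}[see \cite{Gu}]
A \emph{Hecke symmetry} with parameter $q\in\kk^\times$ on an $N$-dimensional
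space $V$ is an operator $R$ on $V\otimes V$ that satisfies the braid
relation and $(R-q)(R+1)=0$. Its symmetric and exterior algebras are
\[
S(R)=T(V)/(\im(R-q)),\qquad\Lambda(R)=T(V)/(\Ker(R-q)).
\]
Its FRT bialgebra $A(R)$ is generated by the entries of an $N\times N$ matrix
$T$, subject to the relations $RT_1T_2=T_1T_2R$.
\end{definition}

Let $B_q=A(R_q)$ be the bialgebra of quantum matrices of Dipper and Donkin
\cite{DD}, where $R_q$ is the corresponding standard Hecke symmetry. Write
$S_q=S(R_q)$ and $\Lambda^i=\Lambda^i(R_q)$. For $q=1$ we have
$B_q=\OO(M_N)$ and $S_q=\Sym(V)$. Put $\PP=\Comod B_q$. Let $\TT\subset\PP$
be the full subcategory of tilting modules, i.e., of direct summands of sums
of tensor products of $\Lambda^1,\dots,\Lambda^N$. We use the following known
facts, which hold over any field.

\medskip\noindent
(T1) The category $\PP$ is a direct sum of module categories over
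quasi-hereditary algebras, the $q$-Schur algebras. Consequently the monoidal
functor $K^b(\TT)\to D^b(\PP)$ is an equivalence. The Grothendieck ring of
$\PP$ is generated by $\Lambda^1,\dots,\Lambda^N$. See \cite{Do}.

\medskip\noindent
(T2) For every $U\in\PP$ there is a nonzero $T\in\TT$ with
$U\otimes T\in\TT$ (cf.\ \cite{CEH}). Let us recall why. There is nothing to
prove if $\PP$ is semisimple. Otherwise $q$ has finite order $\ell$. Put
$n=\ell p^r$ in characteristic $p$, and $n=\ell r$ in characteristic $0$.
The Weyl module $T$ of highest weight $(n-1)(N-1,\dots,1,0)$ coincides with
the induced module of that weight, so it is tilting. For large $r$ this
weight is far from the walls of the dominant chamber. Kempf vanishing and the
tensor identity then give $U\otimes T$ both a good filtration and a Weyl
filtration. See \cite[Chapter 3]{Do}.

\medskip\noindent
(T3) There is a $\mathbb Z[v,v^{-1}]$-linear monoidal category of webs with
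generating objects $1,\dots,N$, finitely many generating morphisms and
finitely many relations, which has the following property. After
specialization to any field, with $v^2=q$, its additive Karoubi envelope is
$\TT$, and the object $i$ goes to $\Lambda^i$. The operator $R_q$ comes from
a morphism of webs. This is the integral form of the theorem of \cite{CKM};
see \cite{BEEO} for $q=1$ and \cite{Br} in general. In the presentations
given there one kills the objects $i>N$, after which finitely many generators
and relations survive. The version of quantum matrices used in \cite{Br} is a
cocycle twist of $B_q$ \cite{AST}, so its comodule category is monoidally
equivalent to $\PP$.

\medskip\noindent
(T4) The algebras $S_q$ and $B_q$ have bases of ordered monomials. They are
Koszul, of global dimensions $N$ and $N^2$. Suppose $q$ has finite order
$\ell$. Then the $\ell$-th powers of the generators of $B_q$ generate a
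central subbialgebra isomorphic to $\OO(M_N)$. The $\ell$-th powers of the
generators of $S_q$ generate a central subalgebra, which is the standard
$\OO(M_N)$-comodule algebra $\Sym(V)$. Both $B_q$ and $S_q$ are finite
modules over these subalgebras. See \cite{DD} and \cite[\S3.2]{Do}.

\begin{proposition}\label{extension}
Let $F:\TT\to\Vect$ be a linear monoidal functor with
$\dim F(\Lambda^i)=\binom Ni$ for $1\le i\le N$. Then $F$ extends to a
classical fiber functor on $\PP$.
\end{proposition}

\begin{proof}
Apply $F$ termwise to complexes. By (T1) we get a triangulated monoidal
functor $F:D^b(\PP)\to D^b(\Vect)$. The Euler characteristic of $F(U)$ equals
$\dim U$, since both sides are ring homomorphisms on the Grothendieck ring and
they agree on the $\Lambda^i$.

Given $U\in\PP$, choose $T$ as in (T2). Then $F(T)$ is a nonzero space placed
in degree $0$. The complex $F(U)\otimes F(T)\simeq F(U\otimes T)$ has
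cohomology only in degree $0$. Hence so does $F(U)$. It follows that
$U\mapsto H^0F(U)$ is exact and monoidal on $\PP$ and preserves dimensions.
\end{proof}

\begin{lemma}\label{presentation}
Let $J$ be a cocycle on $B_q$, and let $R$ be the operator $F_J(R_q)$ on
$F_J(V)\otimes F_J(V)$. Then $(S_q)_J\simeq S(R)$ and $B_q^J\simeq A(R)$.
These algebras are Koszul, with Hilbert series $(1-t)^{-N}$ and
$(1-t)^{-N^2}$ and global dimensions $N$ and $N^2$.
\end{lemma}

\begin{proof}
Twisting takes the tensor algebra of a comodule to a tensor algebra. By Lemma
\ref{elementary}, it preserves the ideal generated by a subcomodule. So we
only have to rewrite the quadratic relations. Let $\mathsf J$ be the matrix
of the monoidal structure on $V\otimes V$. Then
$R=\mathsf J^{-1}R_q\mathsf J$, and the twisted product of $T_1$ and $T_2$ is
$\mathsf J^{-1}T_1T_2\mathsf J$. This gives the stated presentations. The
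rest follows from (T4) and Lemma \ref{elementary}(2).
\end{proof}

\subsection{The modular case}

\begin{proposition}\label{PI}
Let $\kk=\Fp$, $q\in\kk^\times$, and let $J$ be a cocycle on $B_q$. Then
$(S_q)_J$ and $B_q^J$ are Noetherian domains and satisfy a polynomial
identity.
\end{proposition}

\begin{proof}
The element $q$ has finite order, so (T4) applies. Let $A$ be $S_q$ or
$B_q$, and let $Z\subset A$ be the subalgebra described in (T4). Write $A'$
and $Z'$ for their twists, one-sided in the first case and two-sided in the
second. The twist $Z'$ depends only on the restriction of $J$ to
$\OO(M_N)$.

In the first case $Z'$ is an algebra of the form considered in Corollary
\ref{monoid}. In the second case $Z=\Sym(W)$, where $W$ is the span of the
$N^2$ generators. The space $W$ is a comodule over
$\OO(M_N)^{\rm cop}\otimes\OO(M_N)$. Its coaction defines a bialgebra map
from $\OO(M_{N^2})$ to this bialgebra. Pull back $J^{-1}\otimes J$ along it.
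We see that $Z'$ is again of the form considered in Corollary \ref{monoid}.
So in both cases $Z'$ is finite over a finitely generated commutative
subalgebra $C$.

We have $A=ZE=EZ$, where $E$ is the sum of finitely many homogeneous
components of $A$. By Lemma \ref{elementary}, $A'=Z'E=EZ'$. Thus $A'$ is a
finite $C$-module on each side. So it is Noetherian. It also satisfies a
polynomial identity, since right multiplication embeds its opposite algebra
into the endomorphism ring of a finite $C$-module.

By Lemma \ref{presentation}, $A'$ has finite global dimension. A connected
graded Noetherian PI algebra of finite global dimension is a domain, by a
theorem of Stafford and Zhang \cite{SZ}.
\end{proof}

\section{From $\Fp$ to an arbitrary field}\label{lifting}

\subsection{Twisted function algebras}

Now $\kk$ has arbitrary characteristic.

\begin{theorem}\label{matrices}
For every $q\in\kk^\times$ and every Hopf $2$-cocycle $J$ on $B_q$, the
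algebras $(S_q)_J$ and $B_q^J$ are Noetherian domains.
\end{theorem}

\begin{proof}
Choose a square root $v$ of $q$ and bases of the spaces $F_J(\Lambda^i)$. By
(T3), the restriction of $F_J$ to $\TT$ is given by finitely many matrices
that satisfy the web relations. Their entries, together with $v^{\pm1}$,
generate a finitely generated subring of $\kk$. Such a ring has a
homomorphism to $\Fp$ for some $p$. By Chevalley's extension theorem, this
homomorphism extends to a valuation ring $O$ of $\kk$, with maximal ideal
$\m$ and $O/\m=\Fp$. We denote reduction modulo $\m$ by a bar.

The reduced matrices satisfy the web relations with parameter $\bar v$. So
they define a monoidal functor on the category $\TT$ over $\Fp$, with the
same dimensions. By Proposition \ref{extension}, it comes from a cocycle on
$B_{\bar q}$. The operator $R=F_J(R_q)$ has entries in $O$, and the operator
attached to the new cocycle is $\bar R$.

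Let $A$ be $S(R)$ or $A(R)$, and let $\bar A$ be $S(\bar R)$ or $A(\bar R)$
accordingly. By Lemma \ref{presentation}, $A$ is the algebra in the theorem,
and $A$ and $\bar A$ have the same Hilbert series. By Proposition \ref{PI},
$\bar A$ is a Noetherian domain.

Let $A_O\subset A$ be the $O$-subalgebra generated by the standard
generators. Each homogeneous component of $A_O$ is a finitely generated
torsion-free module over a valuation ring, so it is free. Hence $A_O/\m A_O$
has the same Hilbert series as $A$. Its generators satisfy the defining
relations of $\bar A$. Therefore $A_O/\m A_O\simeq\bar A$.

Every nonzero homogeneous element of $A$ has a scalar multiple in $A_O$ with
nonzero image in $\bar A$. As $\bar A$ is a domain, so is $A$.

For a graded left ideal $I\subset A$, let $\bar I$ be the image of
$I\cap A_O$ in $\bar A$. In each degree the module $A_O/(I\cap A_O)$ is
finitely generated and torsion-free, hence free. So $I$ and $\bar I$ have the
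same Hilbert series. A strictly increasing chain of graded left ideals of $A$
therefore gives such a chain in $\bar A$, and must be finite. The ascending
chain condition for graded left ideals implies that the $\mathbb N$-graded
algebra $A$ is left Noetherian. The same argument applies to right ideals.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be an affine group scheme of finite type over a field, $J$ a Hopf
$2$-cocycle on $\OO(G)$, and $A$ a finitely generated commutative
$G$-algebra. Then $A_J$ is Noetherian. In particular, $\OO(G)_J$ and
$\OO(G)^J$ are Noetherian.
\end{theorem}

\begin{proof}
Choose a finite dimensional subrepresentation $V\subset A$ that generates
$A$, and put $N=\dim V$. The surjection $\Sym(V)\to A$ is $G$-equivariant,
so $A_J$ is a quotient of $\Sym(V)_J$. The latter algebra is the twist of
$\Sym(V)$ by the pullback of $J$ along the bialgebra map
$\OO(M_N)\to\OO(G)$. It is Noetherian by Theorem \ref{matrices} with $q=1$.
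For $\OO(G)^J$, apply this to the group $G^{\rm op}\times G$ and the cocycle
$J^{-1}\otimes J$.
\end{proof}

\subsection{Hecke symmetries}

Let $N\ge2$. Write $[i]_q=1+q+\dots+q^{i-1}$ and
$[N]_q!=[1]_q\cdots[N]_q$.

\begin{theorem}\label{hecke}
Let $R$ be a Hecke symmetry on an $N$-dimensional space over a field, with
$[N]_q!\neq0$. Assume that $\Lambda(R)$ has Hilbert series $(1+t)^N$. Then
$S(R)$ and $A(R)$ are Koszul Noetherian domains, with Hilbert series
$(1-t)^{-N}$ and $(1-t)^{-N^2}$.
\end{theorem}

\begin{proof}
The Hecke algebra $\mathcal H_d$ acts on $V^{\otimes d}$ through $R$, and
also through $R_q$. Let $a_i=\sum_{w\in S_i}(-q)^{-l(w)}T_w$ be the
antisymmetrizer on the first $i$ factors. Since $q\neq-1$, we have
$\Ker(R-q)=\im(R+1)$. So the action of $a_i$ through $R$ on $V^{\otimes i}$
factors through $\Lambda^i(R)$. In particular $a_{N+1}$ acts by zero.

For $i\le N$ the element $a_i$ is a nonzero multiple of an idempotent, and
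its image is isomorphic to $\Lambda^i(R)$. The same is true for $R_q$. Thus
$\TT$ is the additive Karoubi envelope of the full subcategory of tensor
powers of $V$.

The map $\mathcal H_d\to\End_\PP(V^{\otimes d})$ is surjective \cite{DPS}.
Its kernel is zero for $d\le N$, and is generated by $a_{N+1}$ for $d>N$
\cite{Ha}. Hence $R_q\mapsto R$ defines a monoidal functor $F:\TT\to\Vect$
with $F(\Lambda^i)\simeq\Lambda^i(R)$. By Proposition \ref{extension}, it
comes from a cocycle on $B_q$. It remains to apply Lemma \ref{presentation}
and Theorem \ref{matrices}.
\end{proof}

For generic $q$ the assumption on the Hilbert series is also necessary.

\begin{corollary}
Let $\kk$ have characteristic $0$, and let $q$ be equal to $1$ or not a root
of unity. Suppose $\Lambda(R)$ is finite dimensional. Then the following are
equivalent: $(1)$ $S(R)$ is Noetherian; $(2)$ $S(R)$ has subexponential
growth; $(3)$ $\Lambda(R)$ has Hilbert series $(1+t)^N$.
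\end{corollary}

\begin{proof}
Theorem \ref{hecke} gives $(3)\Rightarrow(1)$. The implication
$(1)\Rightarrow(2)$ holds for all locally finite graded algebras \cite{StZ}.

Assume (2), and let $P(t)$ be the Hilbert series of $\Lambda(R)$. The Hilbert
series of $S(R)$ is $1/P(-t)$ \cite{Gu}, so all roots of $P$ have modulus at
least $1$. Since $P$ has integer coefficients and $P(0)=1$, they all have
modulus $1$. They are real and negative \cite{Da,Hai}. So $P$ is a power of
$1+t$, and its linear coefficient is $N$.
\end{proof}

\section{Supports in positive characteristic}\label{supports}

Proposition \ref{pigeonhole} fails when $\kk$ contains an element
transcendental over $\mathbb F_p$. Indeed, a bicharacter of $\mathbb Z^2$
built from such an element gives a cocycle on $\OO(\mathbb G_m^2)$ with
infinite support. We now deduce from Theorem \ref{main} that tori are the only
source of infinite supports. The lemma we need is a special case of
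Stafford's results on links between prime ideals \cite{St}. Here is a direct
proof.

\begin{lemma}\label{links}
Let $K$ be a Noetherian algebra, $\kk=K/I$ a one-dimensional module, and
$n\ge1$. Up to isomorphism, only finitely many simple right modules $U$ of
dimension $n$ have $\Ext^1_K(\kk,U)\neq0$.
\end{lemma}

\begin{proof}
Suppose there are infinitely many. Choose an infinite set $\Sigma$ of them
for which the intersection $\q$ of the annihilators is maximal. Then an ideal
that strictly contains $\q$ kills only finitely many members of $\Sigma$. For
$U\in\Sigma$ take a nonsplit extension $0\to U\to X\to\kk\to0$ and an element
$\xi\in X\setminus U$. Then $X=\xi K$ and $\xi I=U$.

The bimodule $Y=(I\cap\q)/I\q$ is finitely generated on the left and is
killed there by $I$. So it is finite dimensional, and its right annihilator
$\mathfrak a$ has finite codimension. The submodule $\xi(I\cap\q)$ of $U$ is
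a quotient of the right module $Y$. It is therefore zero unless $\mathfrak a$
kills $U$, and this happens for only finitely many $U$.

So for almost all $U$ the ideal $I\cap\q$ kills $X$. If $\q\not\subset I$,
then $I+\q=K$ and $X$ splits. Hence $\q\subset I$, and $X$ is a module over
$K/\q$. This algebra is an infinite dimensional subdirect product of copies
of the algebra of $n\times n$ matrices. Thus it is semiprime and PI, and
$I/\q\neq0$. By Rowen's theorem \cite{Ro}, $I/\q$ contains a nonzero central
element $z$. It acts by zero on $\kk$ and by a nonzero scalar on almost all
$U\in\Sigma$. So $X$ splits for almost all $U$, a contradiction.
\end{proof}

\begin{theorem}
Let $\kk$ have characteristic $p>0$, and let $H$ be the support of a Hopf
$2$-cocycle $J$ on $\OO(G)$. Then the identity component of $H_{\rm red}$ is
a torus.
\end{theorem}

\begin{proof}
The algebra $K=\OO(G)^J$ is finitely generated, and it is Noetherian by
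Theorem \ref{main}. The quotient $H'$ of $H$ by a sufficiently high Frobenius
kernel is smooth and isogenous to $H_{\rm red}$. By Proposition
\ref{support}, $\Rep H'$ is a full subcategory of $\Mod K$ closed under
subquotients. So $H^1(H',U)$ embeds into $\Ext^1_K(\kk,U)$. This space is
finite dimensional, because $K$ is finitely generated.

Let $D$ be the identity component of $H'$, and suppose that $D$ is not a
torus. By Nagata's theorem, $\Rep D$ is not semisimple. So $H^1(D,W)\neq0$
for some simple $D$-module $W$. Since $D$ is smooth, each $W^{(s)}$ is simple
and $H^1(D,W^{(s)})\neq0$. By Shapiro's lemma,
\[
H^1(D,W^{(s)})\simeq H^1(H',\Ind_D^{H'}W^{(s)}).
\]

If $W$ is trivial, there is a nonzero homomorphism $D\to\mathbb G_a$. Its
$p^s$-th powers are linearly independent. So $H^1(D,\kk)$ is infinite
dimensional, which is impossible.

If $W$ is nontrivial, the modules $W^{(s)}$ are pairwise non-isomorphic by
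Lemma \ref{periodic}. For each $s$ choose a composition factor $U_s$ of
$\Ind_D^{H'}W^{(s)}$ with $H^1(H',U_s)\neq0$. The dimensions of the $U_s$ are
bounded. The restriction of $U_s$ to $D$ is a sum of conjugates of $W^{(s)}$
under the finite group $H'/D$. So the $U_s$ fall into infinitely many
isomorphism classes. This contradicts Lemma \ref{links}.
\end{proof}

\begin{example}
The last example of \cite{KMST} produces a twist of the two-dimensional
nonabelian Lie algebra from Verma modules. Here is a modular counterpart.
Let $p>2$, let $G=SL_2$, and let $L$ be the first Frobenius kernel of a Borel
subgroup. Choose a basis $h,x$ of $\Lie L$ with $[h,x]=x$, and a basis
$y_1,y_2$ of the standard representation $V$ such that
\[
xy_1=0,\quad xy_2=y_1,\quad hy_1=\tfrac12y_1,\quad hy_2=-\tfrac12y_2.
\]
The algebra generated by $h$ and $x$ with the relations $[h,x]=x$, $h^p=h$
and $x^p=1$ is a twisted group algebra of $L$. It equals $\End M$, where
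$M=\kk^p$, the element $h$ is diagonal, and $x$ is a cyclic shift.

Put $z=x^{(p+1)/2}$. Then $z^2=x$ and $[h,z]=\frac12z$. A basis of
$\Hom_L(M,M\otimes V)$ is
\[
Y_1=z^{-1}\otimes y_1,\qquad Y_2=z\otimes y_2+hz^{-1}\otimes y_1,
\]
and the product \eqref{star} gives
\[
Y_2*Y_1-Y_1*Y_2=-\tfrac12\,Y_1*Y_1.
\]
Thus the twist of $\kk[y_1,y_2]$ is the Jordan plane. The central subalgebra
provided by Proposition \ref{center} is $\kk[y_1^p,y_2^p]$.
\end{example}

\end{document}
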